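\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PGL}{\mathrm{PGL}_2(\R)}

\begin{document}

\title{The unknotting number is NP--hard, even to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that computing the unknotting number of a knot is NP--hard, as conjectured by Koenig and Tsvietkova. It is NP--hard even to approximate it within a factor of $c^{1/30}$, where $c$ is the number of crossings of the given diagram. The same holds for the unlinking and splitting numbers of two-component links. The exact problem remains NP--hard for prime alternating knots.
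\end{abstract}
\maketitle

\section{Overview}

For a knot diagram $D$, let $u(D)$ be the least number of crossing changes that turn $D$ into a diagram of the unknot. The unknotting number $u(K)$ of a knot $K$ is the minimum of $u(D)$ over all its diagrams. No algorithm is known to compute it.

For links, Koenig and Tsvietkova proved that the unlinking and splitting numbers are NP--hard \cite{KT}. De Mesmay, Rieck, Sedgwick and Tancer independently obtained the result on the unlinking number, together with versions for several four-dimensional invariants \cite{MRST}; see also \cite{CCNS}. These reductions use links with an unbounded number of components, and they control a crossing change through the components that it involves. A knot offers no such control, and the NP--hardness of the unknotting number was left as a conjecture in \cite[Section 4]{KT}. To our knowledge it has remained open, and no hardness of approximation was known for any of these invariants. A recent list of hardness results in the area appears in \cite{TT}.

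In section \ref{sec_unknotting} we prove the conjecture with a polynomial gap: it is NP--hard to tell whether $u(D)\le k$ or $u(K)>c^{1/30}k$, for a $c$-crossing diagram $D$ of a ribbon knot $K$ (Theorem \ref{thm_gap}). We turn any monotone circuit into a knot whose unknotting number equals, up to a constant factor, the least number of true inputs that satisfy the circuit. Encoding a disjunction by a commutator is an idea from \cite{KT}. The main new ingredient is a lower bound for $u(K)$, obtained by applying the Borsuk--Ulam theorem to a sphere of representations of the knot group. The gap for circuits is proved in section \ref{sec_circuits}, without the PCP theorem. Section \ref{sec_splitting} extends the result to the unlinking and splitting numbers of links with two components.

In section \ref{sec_alternating} we show that deciding whether $u(K)=|\sigma(K)|/2$ is NP--hard for prime alternating knots, where $\sigma$ is the signature (Theorem \ref{thm_alt}). The proof uses Donaldson's theorem and is independent of the earlier sections. It also applies to the four-dimensional clasp number. For comparison, unknotting number one is always visible in an alternating diagram \cite{McCoy}, and so is equality in the signature bound for special alternating knots \cite{McCoyPark}.

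We do not decide whether $u(K)$ is computable, or whether the condition $u(K)\le k$ is NP--hard for some fixed $k$. The exponent $1/30$ is not optimized.

\section{The minimum monotone satisfying assignment problem}
\label{sec_circuits}

A \emph{monotone circuit} $\Phi$ is an acyclic circuit of \textsc{and} and \textsc{or} gates, each with two arguments, with one output and no constants. A set $S$ of inputs \emph{satisfies} $\Phi$ if the output is true when exactly the inputs in $S$ are true. Let $\tau(\Phi)$ be the least size of such a set.

\vspace{0.14in}
\textsc{minimum monotone satisfying assignment}: Given a monotone circuit $\Phi$ and an integer $k$, is $\tau(\Phi)\le k$?
\vspace{0.14in}

Subpolynomial hardness of approximation for $\tau$ is known \cite{ABMP,DinurSafra,Hirahara}, as is polynomial hardness for a variant in which the circuit may contain negations \cite{Umans}; see \cite{GLRZ} for a recent account. We need a polynomial gap without negations, which we have not found in the literature. Hashing was used for monotone circuits by Marx \cite{Marx}, and singling out one polynomial from a short list by its value at a point is a standard device in list decoding.

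\begin{thm}
\label{thm_circuit}
Let $\Psi$ be a formula in conjunctive normal form with $m$ variables and at most $m$ clauses. Let $\ell\ge2$ be an integer and $q\ge 2m^2\ell^2$ a prime. In time polynomial in $q$ one can construct a monotone circuit $\Phi$ with $mq^2$ inputs and $O(mq^4)$ gates such that $\tau(\Phi)\le mq$ if $\Psi$ is satisfiable, and $\tau(\Phi)\ge \ell q/2$ otherwise.
\end{thm}

\begin{proof}
View a binary string $p=p_1\dots p_i$ as an assignment to the first $i$ variables. A \emph{test} $y$ is either an element of $\Fq$ or a clause. For $y\in\Fq$ put $h_y(p)=\sum_j p_jy^{j-1}$. For a clause $y$ put $h_y(p)=1$ if $p$ makes some literal of $y$ true, and $h_y(p)=0$ otherwise. In both cases $h_y$ vanishes on the empty string, and
\[
h_y(p_1\dots p_i)=T_{i,y,p_i}\bigl(h_y(p_1\dots p_{i-1})\bigr)
\]
for an explicit map $T_{i,y,p_i}$ that is at most two-to-one.

The inputs of $\Phi$ are $X_i(y,w)$, for $1\le i\le m$ and $y,w\in\Fq$. In what follows $x,v\in\Fq$, $y$ is a test, and $w$ lies in $\Fq$ or $\{0,1\}$ according to the type of $y$. Let $P_0(x,v;y,w)$ be true exactly when $v=w=0$. For $1\le i\le m$ define
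\begin{align*}
Q_i(x,v;y,w)&=\bigvee_{a\in\{0,1\}}\ \ \bigvee_{T_{i,x,a}(v')=v,\ T_{i,y,a}(w')=w} P_{i-1}(x,v';y,w'),\\
R_i(x,v)&=\bigwedge_{y\in\Fq}\ \bigvee_{w\in\Fq}\bigl(X_i(y,w)\wedge Q_i(x,v;y,w)\bigr),\\
P_i(x,v;y,w)&=Q_i(x,v;y,w)\wedge R_i(x,v).
\end{align*}
The output is the disjunction of
\begin{equation}
\label{eq_output}
\bigwedge_{x\in\Fq}\ \bigvee_{v\in\Fq}\ \bigwedge_{\text{clauses }y}P_m(x,v;y,1)
\end{equation}
with the conjunction of all inputs. This takes $O(mq^4)$ gates. The output is not a constant function, so the constants can be eliminated.

Suppose $\Psi$ has a satisfying assignment, and let $p^i$ be its prefix of length $i$. Make the $mq$ inputs $X_i(y,h_y(p^i))$ true. By induction on $i$, the gate $P_i(x,h_x(p^i);y,h_y(p^i))$ is true for all $x$ and all tests $y$. Hence \eqref{eq_output} is true.

Conversely, suppose $S$ satisfies $\Phi$ and $|S|<\ell q/2$. Not all inputs are in $S$, so \eqref{eq_output} is true. Let $L_0$ consist of the empty string. Let $C_i$ consist of the one-bit extensions of strings in $L_{i-1}$, and put
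\[
L_i=\{p\in C_i:\ X_i(y,h_y(p))\in S\text{ for all }y\in\Fq\}.
\]
Two distinct strings of length $i$ have the same value of $h_y$ for fewer than $m$ elements $y\in\Fq$. So $\ell$ strings in $L_i$ would give $|S|\ge \ell q-m\binom{\ell}{2}\ge \ell q/2$. Therefore $|L_i|<\ell$ and $|C_i|<2\ell$ for all $i$. It follows that fewer than $m\cdot2\ell^2\cdot m\le q$ elements $x$ fail to make $h_x$ injective on every $C_i$. Fix an $x$ for which it is injective on every $C_i$.

We claim that if $P_i(x,v;y,w)$ is true, then some $p\in L_i$ has $h_x(p)=v$ and $h_y(p)=w$. This is clear for $i=0$. Assume it for $i-1$. Then every true gate $Q_i(x,v;y,w)$ has such a string $p$ in $C_i$, and $p$ is determined by $v$ alone. If $R_i(x,v)$ is true as well, then for every $y'\in\Fq$ there is a $w'$ such that $X_i(y',w')\in S$ and $Q_i(x,v;y',w')$ is true. The string attached to this last gate is again $p$, so $w'=h_{y'}(p)$. Thus $p\in L_i$, proving the claim.

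Finally, \eqref{eq_output} gives a $v$ such that $P_m(x,v;y,1)$ is true for all clauses $y$. The unique $p\in L_m$ with $h_x(p)=v$ then satisfies every clause.
\end{proof}

\section{Unknotting number}
\label{sec_unknotting}

\textsc{unknotting number}: Given a diagram of a knot $K$ and an integer $k$, is $u(K)\le k$?
\vspace{0.14in}

The version asking whether $u(K)=k$ is covered by Theorem \ref{thm_alt}.

\begin{thm}
\label{thm_gap}
Given a diagram $D$ with $c$ crossings of a ribbon knot $K$ and an integer $k\ge 1$, it is NP--hard to distinguish the case $u(D)\le k$ from the case $u(K)>c^{1/30}k$. In particular, \textsc{unknotting number} is NP--hard, and both $u(K)$ and $u(D)$ are NP--hard to approximate within a factor of $c^{1/30}$.
\end{thm}

We deduce this from Theorem \ref{thm_circuit} and the following statement.

\begin{thm}
\label{thm_transfer}
From a monotone circuit $\Phi$ with $n$ inputs and $s\ge1$ gates one can construct, in polynomial time, a diagram $D$ with $O(n^3s^2)$ crossings of a ribbon knot $K$ such that
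\[
\tfrac12\,\tau(\Phi)\le u(K)\le u(D)\le 8\,\tau(\Phi).
\]
\end{thm}

\subsection{A lower bound from representations.}

Let $G$ be the group of a knot $K$ and let $\mu\in G$ be a meridian. In $\PGL$ consider the elements
\[
r=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
E(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad
F(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad
\Delta(\lambda)=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix}.
\]
Conjugation by $r$ inverts $E(a)$ and $F(a)$ and fixes $\Delta(\lambda)$.

\begin{defn}
An \emph{odd family} over $S^{d-1}$ consists of homomorphisms $\rho_v\colon G\to\PGL$, for $v\in S^{d-1}$, such that $\rho_v(\mu)=r$ and, for every $g\in G$, the map $v\mapsto\rho_v(g)$ is continuous and $\rho_{-v}(g)=r\rho_v(g)r$.
\end{defn}

The next proof starts from the known fact that $u(K)$ relations of a special form make $G$ cyclic \cite{MaQiu,JKRS}. Topological arguments on spaces of representations were used to show that quotient groups are nontrivial in \cite{GR,Howie}.

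\begin{lemma}
\label{lem_BU}
Suppose $K$ has an odd family over $S^{d-1}$.

(a) If $g_1,\dots,g_m\in G$ and $2m<d$, then for some $v$ all the elements $\rho_v(g_i)$ commute with $r$.

(b) If no $\rho_v$ has image $\{1,r\}$, then $u(K)\ge d/2$.
\end{lemma}

\begin{proof}
An element of $\PGL$ is represented by a matrix $(a_{ij})$ of determinant $\pm1$, unique up to sign. So $f=(a_{11}a_{12},\,a_{21}a_{22})$ is a continuous map $\PGL\to\R^2$. It changes sign under conjugation by $r$. It vanishes only on diagonal and antidiagonal matrices, and these commute with $r$ in $\PGL$. The map $v\mapsto (f(\rho_v(g_i)))_{i}$ from $S^{d-1}$ to $\R^{2m}$ is odd, so it has a zero by the Borsuk--Ulam theorem. This proves (a).

For (b), take any diagram of $K$ and mark $m$ crossings. Let $K'$ be the knot obtained by changing them. Use the Wirtinger presentation with one generator for each edge between consecutive crossings. At each marked crossing add a relation equating a generator on the overstrand with one on the understrand. All four generators at that crossing become equal, whichever strand is on top. So the resulting quotient $Q$ of $G$ is also a quotient of the group of $K'$. Since all generators are conjugate to $\mu$, each added relation is equivalent to one of the form $g_i\mu=\mu g_i$.

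If $K'$ is the unknot, then $Q$ is generated by $\mu$. If moreover $2m<d$, then by (a) some $\rho_v$ factors through $Q$, and so has image $\{1,r\}$.
\end{proof}

\subsection{Knots built from words.}

A \emph{system} consists of letters $\zeta_1,\dots,\zeta_N$, each declared to be a \emph{source} or a \emph{wire}, together with a \emph{control word} $w_j$ in the letters $\zeta_1^{\pm1},\dots,\zeta_N^{\pm1}$ for each $j$. We associate a knot diagram to a system. All bands below are drawn flat, without twists.

For each $j$ draw two concentric circles, an outer one $O_j$ and an inner one $I_j$. Place these pairs side by side, with centers on a horizontal line. A thin strip around this line is called the \emph{box}. Join $O_j$ to $O_{j+1}$ by a band below the box. In the left half of the $j$th annulus draw a band $\eta_j$ that starts above the box, runs down through it, and ends on $I_j$ below it. The upper end of $\eta_j$ is attached as follows; see Figure \ref{fig_gadgets}.
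\begin{itemize}
\item If $\zeta_j$ is a wire, it is attached to $O_j$.
\item If $\zeta_j$ is a source, join $O_j$ to $I_j$ at the top of the annulus by a short radial band, the \emph{pin}. Draw a small circle $R_j$ in the annulus so that the pin passes over its upper arc and under its lower arc. Attach $\eta_j$ to the left side of $R_j$.
\end{itemize}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.15,band/.style={line width=3pt,gray}]
\draw (0,0) circle (1.6); \draw (0,0) circle (0.7);
\draw (0.35,1.15) arc (0:180:0.35 and 0.17);
\draw[line width=6pt,white] (0,1.2)--(0,1.45);
\draw[band] (0,0.7)--(0,1.6);
\draw[line width=4pt,white] (-0.12,0.98)--(0.12,0.98);
\draw (-0.35,1.15) arc (180:360:0.35 and 0.17);
\draw[band] (-0.35,1.15) arc (107:235:1.2) -- (235:0.7);
\node at (0,1.8) {\small pin}; \node at (0.65,1.05) {\small $R_j$};
\node at (-1.55,1.2) {\small $O_j$}; \node at (0,-0.47) {\small $I_j$};
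\node at (-0.4,-1.15) {\small $\eta_j$}; \node at (1.15,0) {\small $\zeta_j$};
\draw[band] (1.386,-0.8)--(2.614,-0.8);
\begin{scope}[shift={(4,0)}]
\draw (0,0) circle (1.6); \draw (0,0) circle (0.7);
\draw[band] (125:1.6)--(125:1.15) arc (125:235:1.15) -- (235:0.7);
\end{scope}
\draw[dashed] (-2,-0.22) rectangle (6,0.22);
\end{tikzpicture}
\caption{A source (left) and a wire (right), before the braid is inserted in the dashed box. Thick grey curves are bands.}
\label{fig_gadgets}
\end{figure}

The $j$th piece meets the box, from left to right, in an arc of $O_j$, the band $\eta_j$, an arc of $I_j$, and a pair of adjacent arcs of $I_j$ and $O_j$. We give this last pair the name $\zeta_j$, and treat $\eta_j$ and $\zeta_j$ as thick strands. Let $A_{ji}$ be the following pure braid, read downwards. The strand $\eta_j$ travels to the far side of $\zeta_i$ and returns. It passes in front of everything it meets, except that it passes behind $\zeta_i$ when crossing it from left to right. All other strands stay vertical. Now insert in the box, for $j=1,\dots,N$ in turn, the braid obtained from $w_j$ by substituting $A_{ji}$ for $\zeta_i$, with the last letter of $w_j$ on top.

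The circles form an unlink and the bands join them in the pattern of a tree. So the band sum is a ribbon knot $K$. Its diagram $D$ has $O(N+N\sum_j|w_j|)$ crossings. We take $\mu$ to be a meridian of $O_1$.

Call a homomorphism $\omega$ from the free group on the letters to $\PGL$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(W)] For each wire, $\omega(w_j)$ has the form $E(a)$ or $F(a)$, and $\omega(\zeta_j)=\omega(w_j)^{-2}$.
\item[(S)] For each source, the pair $(\omega(\zeta_j),\omega(w_j))$ has the form $(E(a),\Delta(\sqrt2))$ or $(F(a),\Delta(\sqrt2)^{-1})$.
\end{itemize}

\begin{lemma}
\label{lem_color}
An admissible $\omega$ determines a homomorphism $\rho\colon G\to\PGL$ that sends meridians of $O_j$ and $I_j$ to $r$ and $r\omega(\zeta_j)$. The image of each Wirtinger generator is given by a word in $r$ and the elements $\omega(\zeta_j)$ that does not depend on $\omega$.
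\end{lemma}

\begin{proof}
We label the arcs of $D$ by involutions, so orientations play no role. Label $O_j$ by $r$, $I_j$ by $y_j=r\omega(\zeta_j)$, and $R_j$ by $b_j=\omega(w_j)^{-1}y_j\,\omega(w_j)$. The two edges of a band start with the same label and pass under the same strands, so they keep a common label. Hence a strand that passes under a band emerges with its label unchanged. The circles pass only under bands, so their labels are consistent. It remains to check that each band reaches its end with the label of the circle there. This is clear for the bands between outer circles.

In $A_{ji}^{\pm1}$ the label of $\eta_j$ is conjugated by $(ry_i)^{\pm1}=\omega(\zeta_i)^{\pm1}$. So in the whole box it is conjugated by $\omega(w_j)$. For a source, this takes $b_j$ to $y_j$. For a wire, it takes $r$ to $\omega(w_j)r\omega(w_j)^{-1}=r\omega(w_j)^{-2}=y_j$.

The pin of a source passes once under $R_j$, so we need $b_jrb_j=y_j$. If $y_j=rE(a)$, then $b_j=rE(a/2)$ by (S), and $b_jrb_j=rE(a)$. The case $y_j=rF(a)$ is the same.
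\end{proof}

To \emph{cut} a source means to change the two crossings where its pin passes under $R_j$.

\begin{lemma}
\label{lem_isotopy}
Suppose some sources have been cut. The following changes to the control words preserve the knot type.

(a) Replacing a control word by one that is equal to it in the free group.

(b) Erasing $\zeta_j^{\pm1}$ from all control words, if $\zeta_j$ is a cut source or a wire with empty control word.

(c) Replacing $w_j$ by the empty word, if $\zeta_j$ is a wire that occurs in no control word.

If all control words are empty, the knot is trivial.
\end{lemma}

\begin{proof}
Part (a) is a braid isotopy. Call an embedded disk a \emph{finger} if its boundary consists of an arc of the knot and a second arc, the base, and it is otherwise disjoint from the knot. A finger can be retracted to its base. So replacing it by another finger with the same base preserves the knot type.

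For (b), first let $\zeta_j$ be a cut source. Pull $R_j$ to the left, out from under the pin. Consider the part of the right half of the annulus that runs from the bottom of the box up to the pin. If instead $\zeta_j$ is a wire with empty control word, take the region that starts in the same way, continues over the top of $I_j$ and down between $I_j$ and $\eta_j$, and ends where $\eta_j$ meets $I_j$. In both cases, a band that crosses the region passes entirely in front of it or entirely behind it. So the region is a finger. Replace it by a finger with the same projection that lies behind all these bands, and put $R_j$ back if it was moved. This turns every $A_{ij}^{\pm1}$ into a trivial braid.

In (c), all bands that cross the disk bounded by $I_j$ pass in front of it. So this disk together with $\eta_j$ is a finger based on $O_j$. Replace it by the finger in which $\eta_j$ runs straight down behind the other bands.

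If all control words are empty, the knot is a connected sum of ribbon knots with diagrams of at most four crossings. These are trivial, since the trefoil and the figure-eight knot are not slice.
\end{proof}

\subsection{The reduction.}

We write $[g,h]=ghg^{-1}h^{-1}$. For $t\in\{1,2,3,4\}$ put $\epsilon_t=(-1)^t$, and let $U_t=F$ for odd $t$ and $U_t=E$ for even $t$. Multiplying matrices gives
\begin{gather}
\label{eq_comm}
[\Delta(\lambda)^{\epsilon_t},U_t(a)]=U_t\bigl((\lambda^2-1)a\bigr),\\
\label{eq_four}
U_1(-a/\lambda)\,U_2(a)\,U_3(a)\,U_4(-a/\lambda)=\Delta(\lambda)\quad\text{if }\lambda=1+a^2 .
\end{gather}

\begin{proof}[Proof of Theorem \ref{thm_transfer}]
Number the inputs $1,\dots,n$, and order the gates so that each comes after its arguments. We define a system, along with a four-letter word $h_{g,i}$ for every input or gate $g$ and every $i\in\{1,\dots,n\}$.

For each input $l$ take four sources $\alpha_{l,1},\dots,\alpha_{l,4}$, and put $h_{l,i}=\alpha_{l,1}\alpha_{l,2}\alpha_{l,3}\alpha_{l,4}$ for all $i$. For each gate $g$ and each $i$ take four sources $\alpha_{g,i,t}$ and four wires $\beta_{g,i,t}$, and put $h_{g,i}=\beta_{g,i,1}\beta_{g,i,2}\beta_{g,i,3}\beta_{g,i,4}$. If $g$ has arguments $g'$ and $g''$, the control word of $\beta_{g,i,t}$ is
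\[
[(h_{g',i}h_{g'',i})^{\epsilon_t},\alpha_{g,i,t}]\ \text{ for \textsc{and}},\qquad
[h_{g',i}^{\epsilon_t},[h_{g'',i}^{\epsilon_t},\alpha_{g,i,t}]]\ \text{ for \textsc{or}}.
\]
Let $o$ be the output and put $W=h_{o,1}h_{o,2}\cdots h_{o,n}$. Every source with last index $t$ has control word $W^{\epsilon_t}$. There are $O(ns)$ letters and the control words have length $O(n)$. So the diagram $D$ of this system has $O(n^3s^2)$ crossings.

\emph{The upper bound.} Let $S$ satisfy $\Phi$. Cut the sources $\alpha_{l,t}$ with $l\in S$, using $8|S|$ crossing changes, and erase these letters by Lemma \ref{lem_isotopy}(b). Then $h_{l,i}$ is empty for $l\in S$. Go through the true gates in order. At such a gate $g$, the words $h_{g',i}$ of its true arguments are already empty, so the control words of its wires are trivial in the free group. By parts (a) and (b) we may erase these wires, and $h_{g,i}$ becomes empty. In the end $W$ is empty, and so are the control words of all sources. A wire of a gate now occurs only in control words of wires of later gates. So we may apply part (c) to the gates in reverse order, until all control words are empty. The knot is therefore trivial, and $u(D)\le8\tau(\Phi)$.

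\emph{The lower bound.} For $z\in\R^n$ we define a homomorphism $\omega_z$ and numbers $\lambda_{g,i}\ge1$ such that $\omega_z(h_{g,i})=\Delta(\lambda_{g,i})$. Write $(c_1,c_2,c_3,c_4)(\lambda)=(-1/\lambda,1,1,-1/\lambda)$. For an input $l$ put
\[
\lambda_{l,i}=1+z_l^2,\qquad \omega_z(\alpha_{l,t})=U_t\bigl(c_t(\lambda_{l,i})z_l\bigr).
\]
For a gate $g$, abbreviate $\lambda'=\lambda_{g',i}$ and $\lambda''=\lambda_{g'',i}$. Let $\gamma=(\lambda'\lambda'')^2-1$ for \textsc{and}, and $\gamma=(\lambda'^2-1)(\lambda''^2-1)$ for \textsc{or}. Put $\lambda_{g,i}=1+\gamma^2z_i^2$ and
\[
\omega_z(\alpha_{g,i,t})=U_t\bigl(-\tfrac12c_t(\lambda_{g,i})z_i\bigr),\qquad
\omega_z(\beta_{g,i,t})=U_t\bigl(\gamma\, c_t(\lambda_{g,i})z_i\bigr).
\]
By \eqref{eq_four}, $\omega_z(h_{g,i})=\Delta(\lambda_{g,i})$ in all cases. By \eqref{eq_comm}, the control word of $\beta_{g,i,t}$ is sent to $U_t(-\frac12\gamma\, c_t(\lambda_{g,i})z_i)$, so (W) holds. Also $\omega_z(W)=\Delta(P(z))$, where $P=\prod_i\lambda_{o,i}$. Hence $\omega_z$ is admissible whenever $P(z)=\sqrt2$.

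By induction, each $\lambda_{g,i}$ is a polynomial in $z_1^2,\dots,z_n^2$ with nonnegative coefficients and constant term $1$. The same is true of $P$. In particular $\omega_z$ depends continuously on $z$, and $\omega_{-z}=r\omega_zr$. Let $Z(z)$ be the set of inputs $l$ with $z_l=0$. If $z_i\neq0$, another induction shows that $\lambda_{g,i}=1$ exactly when $g$ is true on $Z(z)$. So $P(z)>1$ whenever $Z(z)$ does not satisfy $\Phi$; note that such a $z$ is nonzero.

Let $d=\tau(\Phi)$. For $v=(v_0,\dots,v_{d-1})\in S^{d-1}$ define $z(v)\in\R^n$ by $z(v)_l=\sum_jv_jl^j$. A nonzero polynomial of degree less than $d$ has fewer than $d$ roots, so $Z(z(v))$ is too small to satisfy $\Phi$. Thus $\theta\mapsto P(\theta z(v))$ increases from $1$ to $\infty$, with positive derivative for $\theta>0$. It takes the value $\sqrt2$ at a unique $\theta(v)>0$, which is a continuous even function of $v$. Let $\rho_v$ be the representation that Lemma \ref{lem_color} associates with $\omega_{\theta(v)z(v)}$. These form an odd family, and the image of each contains $\Delta(\sqrt2)$. By Lemma \ref{lem_BU}(b), $u(K)\ge\tau(\Phi)/2$.
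\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
Let $\Psi$ be a 3--\textsc{SAT} formula. After adding unused variables, it has $m$ variables and at most $m$ clauses, with $m$ larger than any given constant. Put $\ell=m^{32}$ and choose a prime $q$ between $2m^2\ell^2$ and $4m^2\ell^2$. Theorems \ref{thm_circuit} and \ref{thm_transfer} give, in time polynomial in $m$, a diagram $D$ with
\[
c=O\bigl((mq^2)^3(mq^4)^2\bigr)=O(m^{929})
\]
crossings. Put $k=8mq$. If $\Psi$ is satisfiable, then $u(D)\le k$. If not, then $u(K)\ge\ell q/4=m^{31}k/32$. This exceeds $c^{1/30}k$ for large $m$, because $929/30<31$.
\end{proof}

In these instances $k$ grows with the diagram, so the following is left open.

\begin{question}
Is there a fixed $k$ for which deciding whether $u(K)\le k$ is NP--hard?
\end{question}

\section{Unlinking and splitting numbers}
\label{sec_splitting}

The \emph{unlinking number} and the \emph{splitting number} of a link are the least numbers of crossing changes, over all diagrams, that produce an unlink and a split link respectively. As in \cite{KT}, any crossing may be changed.

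\vspace{0.14in}
\textsc{two-component splitting number}: Given a diagram of a link with two components and an integer $k$, is the splitting number at most $k$?
\vspace{0.14in}

\begin{thm}
\label{thm_split}
Given a diagram with $c$ crossings of a two-component link and an integer $k\ge1$, it is NP--hard to distinguish the case where at most $k$ crossing changes in the diagram produce an unlink from the case where the splitting number exceeds $c^{1/30}k$.
\end{thm}

\begin{proof}
Add to the diagram in Theorem \ref{thm_transfer} a circle $C$ on the far left. Let one of its arcs pass through the box and follow the control word $W$, in the same way as the bands $\eta_j$. The number of crossings is still $O(n^3s^2)$. The fingers in Lemma \ref{lem_isotopy} are disjoint from $C$, so the lemma continues to hold. After $8\tau(\Phi)$ crossing changes all control words can be made empty, and $K\cup C$ becomes an unlink.

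Let $\kappa\in G$ represent the free homotopy class of $C$. Reading the labels of the strands that $C$ passes under shows that $\rho_v(\kappa)$ is conjugate to $\Delta(\sqrt2)^{\pm1}$ for every $v$. In particular it has infinite order.

Suppose that changing $m<\tau(\Phi)/2$ marked crossings in some diagram of $K\cup C$ gives a split link $K'\cup C'$. Form the quotient $Q$ of $G$ as in Lemma \ref{lem_BU}, using the marked self-crossings of $K$. Each of these contributes one element $g_i$. The class of $C$ is given by a word in the Wirtinger generators of $K$, and the word for $C'$ differs from it by inserting or deleting one letter for each marked crossing between $C$ and $K$. The word for $C'$ is trivial in the group of $K'$, hence in $Q$. So in $Q$ the element $\kappa$ is a product of conjugates $g_i\mu^{\pm1}g_i^{-1}$, one for each such crossing. We have used at most $m$ elements $g_i$ in all. By Lemma \ref{lem_BU}(a), for some $v$ all $\rho_v(g_i)$ commute with $r$. Then $\rho_v$ factors through $Q$ and $\rho_v(\kappa)\in\{1,r\}$, a contradiction.

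The splitting number is therefore at least $\tau(\Phi)/2$, and we conclude as in Theorem \ref{thm_gap}.
\end{proof}

Adding distant unknots to a knot does not change the number of crossing changes needed to reach an unlink. So Theorems \ref{thm_gap} and \ref{thm_split} give the following.

\begin{corr}
The splitting number of two-component links, and the unlinking number of links with any fixed number of components, are NP--hard to approximate within a factor of $c^{1/30}$.
\end{corr}

\section{Alternating knots}
\label{sec_alternating}

Let $c_4(K)$ be the least number of transverse double points of a smoothly immersed disk in $B^4$ bounded by $K$. For any diagram $D$ of $K$ one has $|\sigma(K)|/2\le c_4(K)\le u(K)\le u(D)$.

\vspace{0.14in}
\textsc{alternating unknotting number}: Given an alternating diagram of a prime knot $K$ and an integer $n$, is $u(K)=n$?
\vspace{0.14in}

\begin{thm}
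\label{thm_alt}
Given a reduced alternating diagram $D$ of a prime knot $K$ with $|\sigma(K)|=2n$, it is NP--hard to distinguish the case $u(D)=n$ from the case $c_4(K)>n$. In particular, \textsc{alternating unknotting number} is NP--hard under Karp reductions, and so is the same problem for $c_4(K)$.
\end{thm}

We reduce from planar 3--\textsc{SAT} \cite{Lichtenstein}, in which the incidence graph of variables and clauses is planar. After routine simplifications, each clause has two or three distinct variables and each variable occurs at least twice. We make the incidence graph connected by joining components with clauses $x\vee y$ and $x'\vee y$, where $y$ is a new variable. Then, as usual, we replace each variable by one copy per occurrence, joined in a cycle of implications that follows the planar order. After negating some variables, we have a formula $\Psi$ with connected planar incidence graph in which every variable occurs twice positively and once negatively.

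For each variable draw a quadrilateral $abcd$, whose vertices we call \emph{corners}. The sides $ab$, $bc$, $cd$ are \emph{ports} and stand for the three occurrences, with $bc$ the negative one. For each clause with $e$ literals draw a polygon with $3e$ sides. It has the ports of its literals as $e$ disjoint sides, and one more vertex, a \emph{joint}, between any two consecutive ports. The planar embedding lets us draw all these polygons with disjoint interiors. Triangulate each clause polygon by joining its joints to each other and then dividing the remaining quadrilaterals. Every diagonal, and every side of a clause polygon that is not a port, then has a joint as an endpoint.

We build a plane graph $\Gamma$ whose vertices are of two kinds, \emph{hubs} and \emph{terminals}. Corners and joints are terminals.
\begin{itemize}
\item Each side of a clause polygon is an edge, called a \emph{rim edge}. The diagonals and the sides $da$ are not edges.
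\item Each triangle contains a hub, joined once to each of its three vertices.
\item Each quadrilateral $abcd$ contains a hub $z$, joined to $a,b,c,d$ by $2,1,2,1$ edges respectively.
\item Choose a spanning tree on the joints and the corners $a,c,d$ of all variables, made of diagonals and of sides that are not ports, including the sides $da$. One exists since the incidence graph is connected. Along each edge of this tree draw a \emph{connector}, a path of eight edges whose vertices are alternately terminals and hubs. A connector along a rim edge is drawn just outside the clause polygon.
\end{itemize}
The edges other than rim edges join a hub to a terminal, and we call them \emph{spokes}. The number of rim edges at a vertex is $4$ at $b$ and $c$, is $2$ at $a$, $d$ and the joints, and is $0$ elsewhere.

Suppose there are $t$ triangles, $\nu$ variables and $J$ joints, and put $n=t+2\nu$. There are $J+3\nu-1$ connectors. So the number $N$ of spokes and the vertex set $V$ satisfy
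\begin{equation}
\label{eq_count}
N-(|V|-1)=\bigl(3t+6\nu\bigr)-\bigl(t+5\nu+J-1\bigr)+\bigl(J+3\nu-1\bigr)=2n.
\end{equation}

Let $D$ be the alternating diagram with Tait graph $\Gamma$, in which the vertices are the unshaded regions. We choose the mirror image whose Goeritz form is positive definite and call all edges positive. Write $w(x,y)$ for the number of edges between $x$ and $y$. The Goeritz lattice $\Lambda$ is generated by $V$, with the single relation $\sum_{x\in V}x=0$ and the products $x\cdot x=\deg x$ and $x\cdot y=-w(x,y)$ for $x\neq y$.

\begin{lemma}
\label{lem_altupper}
$D$ is a diagram of a prime knot $K$. If $\Psi$ is satisfiable, then $u(D)\le n$.
\end{lemma}

\begin{proof}
A crossing change reverses the sign of an edge. The Reidemeister moves allow us to delete a leaf, a loop bounding a face, or two adjacent parallel edges of opposite signs. They also allow the star--triangle move: a vertex with two positive edges to $x,x'$ and one negative edge to $y$ is replaced by a positive edge $xx'$ and negative edges $xy$, $x'y$. If $x=x'$, the positive edge is a loop and we delete it. Finally, a flype moves an edge past an adjacent connector with the same ends.

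Select one port in each clause. In each triangle of that clause, let the \emph{base} be the side that is, or leads towards, the selected port. Change the spoke to the vertex opposite the base, and apply the star--triangle move. This puts a positive edge along the base and negative edges along the other two sides. Each diagonal is the base of exactly one of its two triangles. So everything in the polygon cancels except at the selected port, which now carries two positive edges. We have used $t$ crossing changes.

If $\Psi$ is satisfiable, select a true literal in each clause. Then at each variable the selected ports form a subset of $\{ab,cd\}$ or of $\{bc\}$. We remove $b$ and $z$ in three steps.

First, if neither $ab$ nor $bc$ is selected, then $b$ is a leaf and we delete it. Otherwise $b$ has a double edge to one vertex $x\in\{a,c\}$ and one edge to $z$. Change the edge $zb$. The star--triangle move replaces $b$ by two negative edges $zx$, which cancel the double edge $zx$.

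Second, cancel each of the double edges $za$, $zc$ that remains by changing one of its edges, except that we keep $zc$ if $cd$ is selected.

Third, if $cd$ is not selected, then $z$ is a leaf and we delete it. Otherwise change $zd$. The star--triangle move replaces $z$ by two negative edges $cd$, which cancel the double edge $cd$.

Each of the double edges $za$, $zc$ has cost one crossing change. Only the tree of connectors is left, and it represents the unknot. So $u(D)\le t+2\nu=n$.

For arbitrary $\Psi$, select any ports, cancel the double edge at each selected port by one more crossing change, and continue as if no port were selected. We reach the unknot again, so $D$ has one component. The graph $\Gamma$ has no loops and is $2$-connected, because it is assembled from $2$-connected pieces sharing edges, with the connectors added as ears. So $D$ is reduced and prime, and $K$ is prime by \cite{Menasco}.
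\end{proof}

The next lemma is an instance of an obstruction developed in \cite{CL,Owens,NagelOwens}; the closest formulation is in \cite{McCoyPark}. We include the proof for the form that we need.

\begin{lemma}
\label{lem_donaldson}
We have $\sigma(K)=-2n$. If $c_4(K)\le n$, then $\Lambda$ embeds in the standard lattice $\Z^N$ so that the sum of the hubs is $(-1,\dots,-1)$ and the orthogonal complement of $\Lambda$ contains $n$ pairwise orthogonal vectors of norm $2$.
\end{lemma}

\begin{proof}
Orient $K$. A crossing has type II if its strands run the same way along the band of the shaded surface, and type I otherwise. By the Gordon--Litherland formula \cite{GL}, $\sigma(K)$ equals $|V|-1$ minus the number of type II crossings. Along the boundary of an unshaded region the orientation reverses exactly at type I crossings, and along that of a shaded region exactly at type II crossings. So the type II edges form a cut of $\Gamma$ whose complement has all degrees even. The spokes have the same property. The symmetric difference of these two sets is a cut with all degrees even. If it were nonempty, the Goeritz form would be singular modulo $2$, whereas $\det K$ is odd. So the type II edges are the spokes, and $\sigma(K)=-2n$ by \eqref{eq_count}.

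Suppose $K$ bounds a disk with $g\le n$ double points. Replacing each by a Hopf annulus gives an oriented surface of genus $g$. The double cover $Y$ of $B^4$ branched along it has $b_2(Y)=2g$ and signature $\sigma(K)$ \cite{KauffmanTaylor}. Hence $g=n$ and $Y$ is negative definite. The small balls around the double points lift to disjoint disk bundles over spheres of Euler number $\pm2$, necessarily $-2$. The intersection form of $Y$ is even. Indeed, any class in $H_2(Y)$ has zero intersection with the connected branch surface, as $H_2(B^4)=0$. It is thus represented in the complement of that surface, which is parallelizable because it covers an open subset of $B^4$.

The double cover $X$ of $B^4$ branched along the pushed-in shaded surface has intersection lattice $\Lambda$ \cite{GL}. The closed manifold $X\cup-Y$ is positive definite, with second Betti number $N$ by \eqref{eq_count}. By Donaldson's theorem \cite{Donaldson} its intersection lattice is $\Z^N$. This contains the orthogonal sum of $\Lambda$ and the lattice of $-Y$. The index is odd, by the Mayer--Vietoris sequence, since $\det K$ is odd.

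Let $\chi$ be the sum of the hubs. Every vertex has an even number of rim edges, so $\chi\cdot x\equiv x\cdot x\pmod 2$ for all $x\in\Lambda$. This congruence extends to the sum with the even lattice of $-Y$, and then to $\Z^N$ because the index is odd. So all coordinates of $\chi$ are odd. As $\chi\cdot\chi=N$, they are $\pm1$, and we can make them $-1$ by changing the signs of basis vectors.
\end{proof}

\begin{lemma}
\label{lem_lattice}
If $\Lambda$ has an embedding as in Lemma \ref{lem_donaldson}, then $\Psi$ is satisfiable.
\end{lemma}

\begin{proof}
Identify vertices with their images in $\Z^N$. A hub $h$ satisfies $h\cdot\chi=h\cdot h$, so its entries are $0$ or $-1$. The supports of the hubs therefore partition the coordinates into \emph{blocks}, the block of $h$ having size $\deg h$. The terminals add up to $(1,\dots,1)$, and the entries of a terminal $x$ in the block of $h$ add up to $w(h,x)$.

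Define the \emph{cost} of a vector $x$ to be $\sum_jx_j(x_j-1)$. Entries $0$ and $1$ cost nothing, entries $-1$ and $2$ cost $2$, and all others cost at least $6$. The cost of a terminal is its number of rim edges, so it is at most $4$. A vector of cost $0$ vanishes on every block where its sum is $0$.

A vector of norm $2$ orthogonal to all hubs is a difference of two basis vectors in the same block. So we get $n$ disjoint \emph{pairs} of coordinates, on each of which every terminal has equal entries. The other coordinates are called \emph{single}. Every hub has a neighbor joined to it by exactly one edge, so no block is a union of pairs. Hence connector blocks contain no pair, triangle blocks at most one, and variable blocks at most two. Since $n=t+2\nu$, these bounds are attained.

\emph{Connectors.} The inner terminals of a connector have cost $0$ and are orthogonal to each other. So its eight coordinates can be numbered so that its $i$th inner vertex is $\pm(e_i+e_{i+1})$, for $1\le i\le7$. A corner or joint $x$ is orthogonal to the middle five of these. Thus $x_2=-x_3=x_4=-x_5=x_6=-x_7$, and these entries vanish because $x$ has cost less than $6$. The block sums now show that $x_1$ and $x_8$ are nonzero only at the respective ends of the connector. So connector blocks contribute nothing to products of distinct corners or joints.

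\emph{Triangles.} In the block of a triangle hub $h$, a terminal $x$ has entries $(w(h,x)-2p,\,p,\,p)$ for some integer $p$. They cost $6p^2$ if $w(h,x)=0$, and $6p^2-4p$ if $w(h,x)=1$. So $p=0$ unless $x$ is a vertex of the triangle, and then $p\in\{0,1\}$. As the terminals add up to $(1,\dots,1)$, one vertex has entries $(-1,1,1)$ and the other two have $(1,0,0)$. Call the side joining these two the \emph{base}.

Let $\langle x,y\rangle$ denote the product taken over the variable blocks only. For distinct corners or joints we have shown that
\begin{equation}
\label{eq_residual}
-\langle x,y\rangle=w(x,y)+\sum_{\text{triangles with side }xy}\pm1,
\end{equation}
where the sign is $+$ exactly when $xy$ is the base. This number is always even.

\emph{Parity.} Restrict the corners and joints to the $2\nu$ single coordinates of variable blocks, and reduce modulo $2$. By \eqref{eq_residual} they become pairwise orthogonal. By the block sums, the $2\nu$ corners $b$ and $d$ have odd norm, so they form an orthonormal basis. Hence the corners $a$, $c$ and the joints have even entries at all single coordinates of variable blocks.

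Write a vector on a variable block as $(p,p';q,q')$, where $p,p'$ are the single entries and $q,q'$ the values on the two pairs. Its sum is $p+p'+2q+2q'$. If its cost is $2$, then one of $p,p'$ is $-1$ or $2$ and all other entries are $0$ or $1$. Consequently:
\begin{itemize}
\item[($*$)] a nonzero vector with sum $0$ and cost at most $2$ is $\pm(1,-1;0,0)$.
\end{itemize}
By ($*$) and parity, the joints vanish on all variable blocks. By \eqref{eq_residual}, each diagonal is then the base of exactly one triangle, and no side of a clause polygon is a base unless it is a port. A polygon has one more triangle than it has diagonals. So exactly one port of each clause is a base, and we call it \emph{selected}. For distinct corners, $\langle x,y\rangle$ is $-2$ if $xy$ is a selected port and $0$ otherwise.

\emph{Variables.} From now on restrict all vectors to the variable blocks, where the corners add up to $(1,\dots,1)$. It follows that the cost of the sum of a set of corners is twice the number of selected ports with exactly one end in the set. Fix a variable whose port $bc$ is selected. We show that $ab$ and $cd$ are not selected.

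Call the blocks of the other variables \emph{foreign}. By ($*$) and parity, $a$ vanishes on them. The single entries of $c$ are even, so each is $0$ or $2$. In a foreign block an entry $2$ would force a negative value on a pair, for a cost of at least $6$. So the single entries of $c$ vanish on foreign blocks.

Suppose $d$ is nonzero on a foreign block. By ($*$) it equals $\pm(1,-1;0,0)$ there, and $cd$ is selected. This uses the whole cost of $d$, so its only other nonzero entry is a $1$ at a single coordinate of its own block. Then $\langle c,d\rangle\ge0$, although it should be $-2$. So $d$ vanishes on foreign blocks. So does $a+b+c+d$, which has cost $0$. The vector $a+b$ therefore equals $-c$ on foreign blocks. It has cost $2$, so it vanishes there by ($*$).

Now work in the variable's own block. There $d$ has sum $1$. After reordering the single coordinates and the pairs, $d=(0,1;0,0)$ if $cd$ is not selected, and $d=(0,-1;1,0)$ if it is. The vector $a+b$ has sum $3$ and cost $2$, so it is one of
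\[
(-1,0;1,1),\quad(0,-1;1,1),\quad(2,1;0,0),\quad(1,2;0,0).
\]
The products of these with $(0,-1;1,0)$ are $2,3,-1,-2$. But $\langle a+b,d\rangle=0$. So $cd$ is not selected, $d=(0,1;0,0)$, and $a+b=(-1,0;1,1)$. Hence $c+d=(2,1;0,0)$. If $ab$ were selected, $a$ would have sum $2$, cost $2$ and even single entries, so it would be $(2,0;0,0)$ or $(0,2;0,0)$. Both contradict $\langle a,c+d\rangle=0$.

Set a variable to be false exactly when its port $bc$ is selected. Then the literal at every selected port is true, so $\Psi$ is satisfied.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_alt}]
The diagram $D$ is constructed from $\Psi$ in polynomial time, and $|\sigma(K)|=2n$ by Lemma \ref{lem_donaldson}. If $\Psi$ is satisfiable, Lemma \ref{lem_altupper} gives $c_4(K)=u(K)=u(D)=n$. If it is not, Lemmas \ref{lem_donaldson} and \ref{lem_lattice} give $c_4(K)>n$.
\end{proof}

Unknot recognition is in NP \cite{HLP}, so a set of crossings together with a certificate of unknottedness certifies an upper bound on $u(D)$. This gives our last statement.

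\begin{corr}
Deciding whether $u(D)\le k$ is NP--complete for alternating knot diagrams $D$.
\end{corr}

\end{document}
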